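\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm0}{Theorem}[section]
\newtheorem{prop0}[thm0]{Proposition}
\newtheorem{lemma0}[thm0]{Lemma}
\theoremstyle{remark}
\newtheorem{rem0}[thm0]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{Covariants for Waring's problem beyond the cactus barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ottaviani's equation for the sums of seven cubes in five variables has degree $15$, but only degree $2$ in the direction of a cube. We determine, up to a logarithmic factor, which secant varieties of a Veronese variety have an equation of this kind, that is of degree larger than $r$ times its degree along $d$-th powers. They exist for all $r$ below the expected generic rank divided by $6\ln d$. For cubics they reach $n^2/34$, whereas linear flattenings stop before $2n+2$. The logarithm cannot be removed: a toric degeneration, modelled on the coin weighing problem, gives an upper bound of the same order when $d=n^4$.
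\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. Let $V$ be a vector space of dimension $n+1\ge 2$, let $d\ge 3$, and put
$$W=S^dV,\qquad N=\dim W=\binom{n+d}{d},\qquad g=\frac{N}{n+1}.$$
We write $X\subset\PP(W)$ for the Veronese variety and $\sigma_r$ for its $r$-secant variety, the closure of the set of sums of $r$ powers $v^d$. The border rank of $\phi\in W$ is the least $r$ such that $\phi$ lies in the cone over $\sigma_r$.

By the theorem of Alexander and Hirschowitz \cite{AH}, the first $\sigma_r$ which fills $\PP(W)$ has $r=\lceil g\rceil$, with four exceptions. In the exceptional cases $\sigma_{\lceil g\rceil}$ is a hypersurface. Three of these hypersurfaces are catalecticant. The equation of the fourth, $\sigma_7$ for $(n,d)=(4,3)$, was found by Ottaviani \cite{Ot}. It has degree $15$, and its cube is, up to a scalar, the determinant of a matrix of order $45$ which is linear in $\phi$ and has rank $6$ when $\phi=v^3$.

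This construction grew into the theory of Young flattenings \cite{LO}. In general a \emph{flattening} is a linear map $\Lambda$ from $W$ to a space of matrices. If $\rho$ is the largest rank of $\Lambda(v^d)$, then $\rk\Lambda(\phi)/\rho$ is a lower bound for the border rank. It is now known that flattenings stay very far from $g$, since the same ratio is also a lower bound for the cactus rank \cite{Ga,Bu}, see also \cite{EGOW}. The cactus rank is at most $2\binom{n+\lfloor d/2\rfloor}{n}$ by \cite{BR}, which is $2n+2$ for cubics, while $g\sim n^2/6$. For $n\times n\times n$ tensors the limit of flattenings has been located within one unit by Lovitz \cite{Lo}.

We keep from Ottaviani's construction only one of its consequences. For a polynomial $P$ on $W$, let $e(P)$ be its \emph{degree along powers}, that is the largest degree in $t$ of $P(\phi+tv^d)$, for $\phi\in W$ and $v\in V$. If $P$ is homogeneous and not constant, we call $\deg P/e(P)$ its \emph{slope}. A polynomial of slope larger than $r$ vanishes on $\sigma_r$. The minors of order $r\rho+1$ of a flattening are of this kind, and Ottaviani's invariant has slope $15/2$.

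These equations have a uniform description. Let $J_k$ be the ideal of $\Sym(W)$ generated by the elements $(v^d)^{k+1}$, which span the summand $S^{d(k+1)}V$ of $S^{k+1}W$. Define the covariant
$$C_{r,k}(\phi)=[\phi^{rk+1}]\in\operatorname{Coker}\left(S^{d(k+1)}V\otimes S^{(r-1)k}W\longrightarrow S^{rk+1}W\right).$$
Its coordinates are the polynomials $P$ of degree $rk+1$ with $e(P)\le k$. The Aronhold invariant is $C_{3,1}$, the three catalecticants are $C_{5,1}$, $C_{9,1}$, $C_{14,1}$, and Ottaviani's invariant is $C_{7,2}$ (Proposition \ref{exceptional}).

Our first result says that the cactus barrier disappears when $k$ is allowed to grow.

\begin{thm0}\label{main}
Let $k=2dn-1$. For every $r\ge 1$, the zero locus of $C_{r,k}$ in $W$ contains the cone over $\sigma_r$ and has dimension at most $6r(n+1)\ln d$. In particular $C_{r,k}$ gives nonzero equations of $\sigma_r$, of degree at most $2dnr$, whenever
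$$r<\frac{g}{6\ln d}.$$
For cubics this holds whenever $r\le (n+3)^2/34$.
\end{thm0}

Recall that the expected dimension of the cone over $\sigma_r$ is $r(n+1)$. Thus, for fixed $d$, the covariant loses only a constant factor, for every $r$.

Let $\mu(n,d)$ be the supremum of the slopes of all polynomials on $W$. Our second result shows that the logarithm is a feature of the problem.

\begin{thm0}\label{upper}
We have $\mu(n,d)\ge g/(6\ln d)$ for all $n$ and $d$. If $n$ is large enough and $d\ge n^4$, then
$$\mu(n,d)\le\frac{600\,N}{n\ln n}.$$
Hence $\mu(n,d)$ has the order of $g/\ln d$ in the range $n^4\le d\le n^c$, for any fixed $c\ge 4$.
\end{thm0}

So for large $n$ and $d\ge n^4$ most proper secant varieties have no equation of Ottaviani's kind, determinantal or not. The situation for $n\to\infty$ is summarized in the following table.
\[\begin{array}{|l|l|l|l|}
\hline
&\textrm{generic rank}&\textrm{flattenings}&\mu(n,d)\\
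\hline
d=3&\sim n^2/6&\le 2n+2&>(n+3)^2/34\\
\hline
d\textrm{ fixed}&\Theta(n^{d-1})&O(n^{\lfloor d/2\rfloor})&\Theta(n^{d-1})\\
\hline
d=n^4&\sim N/n&O(N/2^n)&\Theta\left(N/(n\ln n)\right)\\
\hline
\end{array}\]
A homogeneous $P$ has multiplicity $\deg P-e(P)$ along $X$. Therefore these bounds also estimate the Waldschmidt constant of $X$, which is $1+1/(\mu(n,d)-1)$.

For a single form $\phi\ne 0$, let $\mu(\phi)$ be the supremum of the slopes of the polynomials which do not vanish at $\phi$, and put $\mu(0)=0$. This number lies between all the flattening bounds and the border rank. It is approximated by equations of polynomial degree, and it is stable under specialization.

\begin{thm0}\label{single}
(i) If $\mu(\phi)\ge r+1$, then $C_{r,k}(\phi)\ne 0$ for every $k>(r+1)N$. This applies in particular if $\rk\Lambda(\phi)\ge (r+1)\rho$ for a flattening $\Lambda\neq 0$ of any size.

(ii) Let $f\colon\C^p\to W$ be a polynomial map of degree at most $\delta$, and let $G\subset\C$ have $q>\delta$ elements. The average of $\mu(f(t))$ over $t\in G^p$ is at least $(1-\delta/q)\sup_{t\in\C^p}\mu(f(t))$. In particular the average of $\mu$ over the forms with coefficients in $\{0,1\}$ is at least $g/(12\ln d)$.
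\end{thm0}

The link between secant varieties and polynomials singular along $X$ is not new. The case $k=1$ is the prolongation of the quadrics through $X$, studied in \cite{LM,SS}, and we refer to \cite{SS,SV} for symbolic powers. Dole\v z\'alek and Micha{\l}ek \cite{DM} found the first explicit equations, for the Segre variety, which vanish on a secant variety and not on the corresponding cactus variety. Their separation occurs at rank $n$. Kumar and Volk \cite{KV} proved by a dimension count that $n\times n\times n$ tensors of rank $n^2/300$ satisfy some equation of polynomial degree. The proof of Theorem \ref{main} is also a dimension count, but it takes place on $X$ instead of $\sigma_r$, and this is what controls the slope. Theorem \ref{upper} combines a degeneration in the style of Draisma \cite{Dr}, an inequality of the type of Esnault and Viehweg \cite{EV}, and the counting argument of Erd\H os and R\'enyi for coin weighing \cite{ER}.

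We do not obtain set-theoretic equations for $\sigma_r$. The covariants have exponentially many coefficients and, in contrast with the equations of \cite{Ot,DM}, we have no fast way to evaluate them. We also do not know whether the factor $\ln d$ is needed when $n$ is much larger than $d$.

Section 2 contains the basic properties of the covariants and the classical examples. Theorem \ref{main} is proved in section 3, Theorem \ref{single} in section 4, and the upper bound of Theorem \ref{upper} in section 5.

\section{The exceptional invariants as covariants}

The algebra $\Sym(W)$ acts by differentiation on the polynomials on $W$. We have $e(P)\le k$ if and only if $\partial_x^{k+1}P=0$ for all $x=v^d$, that is if and only if $J_k$ annihilates $P$. In particular differentiation does not increase $e$. If $P$ is homogeneous of degree $D$, the condition says that $P$, seen as a linear form on $S^DW$, vanishes on $(J_k)_D$. This gives the description of the coordinates of $C_{r,k}$ stated in the introduction. From $P(x+\varepsilon\phi)=\varepsilon^DP(\phi+x/\varepsilon)$ we see moreover that
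\begin{equation}\label{mult}
e(P)\le k\quad\Longleftrightarrow\quad\mult_xP\ge D-k\ \textrm{ for all }x\in X.
\end{equation}

Let $\nu_k(\phi)$ be the largest $D$ such that $\phi^D\notin J_k$. Equivalently, it is the largest degree of a homogeneous $P$ with $e(P)\le k$ and $P(\phi)\neq 0$. Thus
$$\mu(\phi)=\sup_{k\ge 1}\frac{\nu_k(\phi)}{k},\qquad\qquad C_{r,k}(\phi)\ne 0\iff\nu_k(\phi)>rk.$$
The first formula resembles the definition of the $F$-thresholds of \cite{HMTW}.

\begin{lemma0}\label{basic}
(i) $C_{r,k}$ vanishes on $\sigma_r$. Hence $\mu(\phi)$ is at most the border rank of $\phi$.

(ii) For every flattening $\Lambda\neq 0$ we have $\mu(\phi)\ge\rk\Lambda(\phi)/\rho$.
\end{lemma0}

\begin{proof}
Let $\phi=x_1+\ldots+x_r$ with $x_i=v_i^d$. Every term in the expansion of $\phi^{rk+1}$ is divisible by some $x_i^{k+1}$, and (i) follows by taking the closure. For (ii), any minor of $\Lambda(\psi)+t\Lambda(v^d)$ has degree at most $\rho$ in $t$. Choose a minor of order $\rk\Lambda(\phi)$ which does not vanish at $\phi$.
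\end{proof}

\begin{prop0}\label{exceptional}
Suppose that $\sigma_r$ is a hypersurface, whose equation $P$ has degree $rk+1$ and satisfies $e(P)\le k$. Then the target of $C_{r,k}$ is one-dimensional, $C_{r,k}=P$ up to a scalar, and $\mu(n,d)=r+1/k$. This applies to the following values.
\[\begin{array}{|l|l|l|l|l|}
\hline
(n,d)&r&k&\mu(n,d)&P\\
\hline
(2,3)&3&1&4&\textrm{Aronhold invariant}\\
\hline
(2,4),\ (3,4),\ (4,4)&5,\ 9,\ 14&1&6,\ 10,\ 15&\textrm{catalecticant}\\
\hline
(4,3)&7&2&15/2&\textrm{Ottaviani's invariant}\\
\hline
\end{array}\]
\end{prop0}

\begin{proof}
Every coordinate of $C_{r,k}$ vanishes on $\sigma_r$ and has the degree of $P$, so it is a scalar multiple of $P$. Let $Q$ have degree $D>re$, where $e=e(Q)$. By Lemma \ref{basic} the derivatives of $Q$ of order less than $D-re$ vanish on $\sigma_r$, so that $P^{D-re}$ divides $Q$. Then $(rk+1)(D-re)\le D$, which means $D/e\le r+1/k$. This slope is attained by $P$.

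For the examples we use the descriptions in \cite{Ot}. The Aronhold invariant is the pfaffian of a skew-symmetric flattening of order $8$ with $\rho=2$. The catalecticants are determinants of order $r+1$ with $\rho=1$. In the last case $2P^3$ is a determinant of order $45$ with $\rho=6$. Since $e(P^j)=je(P)$, we get $e(P)\le 1,1,2$ respectively.
\end{proof}

\section{The covariants in any number of variables}

\begin{lemma0}\label{count}
Let $h=k+1$ and $D\ge h$. The closed cone $Z=\{\phi\in W\mid\phi^D\in J_k\}$ satisfies
$$\dim Z\le 1+D\left(\binom{n+dh}{n}^{1/h}-1\right).$$
\end{lemma0}

\begin{proof}
Let $z=\dim Z$, which we may assume positive. By Noether normalization there is a linear map $\pi\colon W\to U$, with $\dim U=z$, such that $\pi(Z)=U$. Extend $\pi$ to the symmetric algebras. Then $\pi(J_k)$ contains $u^D$ for every $u\in U$, hence it contains $S^DU$. On the other hand $\pi(J_k)$ is generated by at most $\dim S^{dh}V$ elements of degree $h$. It follows that
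$$\dim S^DU\le\binom{n+dh}{n}\dim S^{D-h}U.$$
We conclude by the inequality
$$\frac{\dim S^DU}{\dim S^{D-h}U}=\prod_{j=D-h+1}^{D}\left(1+\frac{z-1}{j}\right)\ge\left(1+\frac{z-1}{D}\right)^h.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inclusion is Lemma \ref{basic}. Let $h=2dn$, let $r\ge 1$ be any real number, and put $D=\lfloor rk\rfloor+1$, so that $h\le D\le rh$. The estimate $\binom ab\le(\mathrm{e}a/b)^b$ gives
$$\binom{n+dh}{n}^{1/h}\le\exp(y),\qquad\textrm{where}\quad y=\frac{1+\ln(1+2d^2)}{2d}.$$
By Lemma \ref{count} we get
\begin{equation}\label{dimZ}
\dim Z\le 1+2dnr\,(\exp(y)-1).
\end{equation}
For $d\ge 3$ we have $y\le 0.66$, hence $\exp(y)-1\le 1.42\,y$. We also have $1+\ln(1+2d^2)\le 4\ln d$. Therefore
\begin{equation}\label{dimZ2}
\dim Z\le 1+5.68\,rn\ln d\le 6r(n+1)\ln d.
\end{equation}
When $r$ is an integer, $Z$ is the zero locus of $C_{r,k}$, and it is different from $W$ if $r<g/(6\ln d)$.

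For $d=3$ we have $\exp(y)=(19\mathrm{e})^{1/6}<1.93$, and (\ref{dimZ}) gives $\dim Z<1+5.6\,rn$. Since $N=1+n(n^2+6n+11)/6$, we get $Z\neq W$ for $r\le(n+3)^2/34$.
\end{proof}

The lower bound of Theorem \ref{upper} follows by taking $r=\mu(n,d)$ in the same argument. For this value $Z=W$, and (\ref{dimZ2}) reads $\mu(n,d)\ge g/(6\ln d)$.

\begin{rem0}
More generally, (\ref{dimZ2}) shows that the general member $\phi$ of any irreducible subvariety of $W$ of dimension $z$ has $\mu(\phi)\ge z/(6(n+1)\ln d)$. If the cone over $\sigma_r$ has dimension $r(n+1)$, its general point therefore satisfies $r/(6\ln d)\le\mu(\phi)\le r$.
\end{rem0}

\begin{rem0}
Lemma \ref{count} holds for any nondegenerate projective variety, with the value of its Hilbert function at $h$ in place of the binomial coefficient. For $n\times n\times n$ tensors and $h=20n$ this value is at most $(21\mathrm{e})^{3n}$, and we get $\dim Z\le 1+16.7\,rn$. So the $r$-secant variety of the Segre variety has equations of slope larger than $r$ for all $1\le r\le n^2/17$.
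\end{rem0}

\section{The slope of a single form}

The next lemma lowers the degree of a polynomial and almost preserves its relative multiplicity. It is a standard use of multiplier ideals, going back to \cite{EV}.

\begin{lemma0}\label{multiplier}
Let $Y\subsetneq\PP^{q-1}$ be an irreducible variety. Let $P$ be a form of degree $D\ge 1$ with multiplicity at least $\theta D$ along $Y$, and suppose that $P(\phi)\neq 0$. For every integer $a\ge 1$ there is a form $Q$ of degree $a$, with $Q(\phi)\ne 0$, which has multiplicity at least $a\theta-q+1$ along $Y$.
\end{lemma0}

\begin{proof}
Let $\mathcal J$ be the multiplier ideal of the $\mathbb{Q}$-divisor $\Delta=\frac aD\operatorname{div}P$, which has degree $a$. It is trivial at $\phi$. If $\mult_Y\Delta\ge\operatorname{codim}Y+j-1$ for an integer $j\ge 1$, the sections of $\mathcal J$ have multiplicity at least $j$ along $Y$ \cite[Example 9.3.5]{La}. Since $\operatorname{codim}Y\le q-1$, they have multiplicity at least $\lfloor a\theta\rfloor-q+2$.

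By the Nadel vanishing theorem \cite[Theorem 9.4.8]{La}, $H^i(\mathcal J\otimes\OO(b-q))=0$ for $i>0$ and $b>a$. So $\mathcal J\otimes\OO(a)$ is $0$-regular, hence globally generated. Take a section which does not vanish at $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
For (i) we prove that, for $k>N$,
\begin{equation}\label{nu}
(k-N)\mu(\phi)\le\nu_k(\phi)\le k\mu(\phi).
\end{equation}
Only the first inequality needs a proof. Let $P$ have slope $s\ge 1$ and $P(\phi)\neq 0$. By (\ref{mult}) we may apply Lemma \ref{multiplier} to $Y=X$, with $\theta=1-1/s$ and $a=\lceil(k-N)s\rceil$. We find $Q$ of degree $a$ such that $Q(\phi)\ne 0$ and
$$e(Q)\le a/s+N-1\le k.$$
Hence $\nu_k(\phi)\ge(k-N)s$, and (\ref{nu}) follows. If $\mu(\phi)\ge r+1$ and $k>(r+1)N$, then $\nu_k(\phi)\ge(k-N)(r+1)>rk$. The statement on flattenings follows from Lemma \ref{basic}.

For (ii), let $P$ be homogeneous of degree $D\ge 1$, with $P\circ f\ne 0$, and let $k=e(P)$. The average multiplicity on $G^p$ of a nonzero polynomial is at most its degree divided by $q$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. Put $m(t)=\mult_{f(t)}P$. Since $m(t)\le\mult_t(P\circ f)$, the average of $m(t)$ is at most $\delta D/q$. Some derivative of $P$ of order $m(t)$ does not vanish at $f(t)$, and it has degree at most $k$ along powers. Thus $\nu_k(f(t))\ge D-m(t)$, and the average of $\mu(f(t))$ is at least $(1-\delta/q)D/k$. Now take the supremum over $P$. The last statement is the case $p=N$, $\delta=1$, $G=\{0,1\}$.
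\end{proof}

\section{The logarithmic loss}

Let $A=\{a\in\Z_{\ge 0}^n\mid a_1+\ldots+a_n\le d\}$. We identify $W$ with $\C^A$ in such a way that the $d$-th power of $(1,t_1,\ldots,t_n)$ has coordinates $t^a$. For any nonempty finite set $B\subset\Z^n$ consider the cone
$$Y_B=\left\{(\lambda t^a)_{a\in B}\mid\lambda\in\C,\ t\in(\C^*)^n\right\}\subseteq\C^B.$$
The degree of a polynomial along $Y_B$ is defined like the degree along powers, and the analogue of (\ref{mult}) holds. Let $\mu(B)$ be the supremum of the corresponding slopes of the homogeneous polynomials on $\C^B$. Thus $\mu(A)=\mu(n,d)$. Since $Y_B$ contains a basis of $\C^B$, we always have $\mu(B)\le|B|$.

We will cut $A$ into pieces which have about $n\ln n$ points each and, nevertheless, slope at most $2$. A \emph{relation} on $B$ is a nonzero vector $c\in\Z^B$ such that $\sum c_a=0$ and $\sum c_aa=0$. Its \emph{length} is $\sum|c_a|$.

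\begin{lemma0}\label{norelation}
If $B$ has no relation of length at most $4|B|$, then $\mu(B)\le 2$.
\end{lemma0}

\begin{proof}
Let $q=|B|$. By the assumption, distinct monomials of degree $2q$ on $\C^B$ restrict to distinct monomials in $(\lambda,t)$. So no nonzero form of degree $2q$ vanishes on $Y_B$. Suppose that $P$ has slope larger than $2$. Then it has multiplicity larger than $\frac12\deg P$ along $Y_B$, and in particular $Y_B$ is not dense. Lemma \ref{multiplier}, with $a=2q$, gives a nonzero form of degree $2q$ vanishing on $Y_B$, a contradiction.
\end{proof}

Given real affine functions $\ell_1,\ldots,\ell_n$ on $\R^n$, we call \emph{cells} the nonempty sets
$$\{a\in\Z^n\mid\lfloor\ell_i(a)\rfloor=b_i\textrm{ for all }i\},\qquad b\in\Z^n.$$

\begin{lemma0}\label{degeneration}
We have $\mu(A)\le\sum_B\mu(B\cap A)$, where $B$ runs over the cells which meet $A$.
\end{lemma0}

\begin{proof}
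Choose $\eta>0$ such that no value $\ell_i(a)$, $a\in A$, lies in an interval $[j-\eta,j)$ with $j\in\Z$. Let $j$ run over a finite interval of integers containing all the $\lfloor\ell_i(a)\rfloor$, $a\in A$. For the cell $B$ with indices $b$, put
$$\psi=\sum_i\sum_j\max(0,\ell_i-j+\eta),\qquad h_B=\sum_i\sum_{j\le b_i}(\ell_i-j+\eta).$$
The function $h_B$ is affine, it is equal to $\psi$ on $A\cap B$, and it is strictly smaller than $\psi$ on $A\setminus B$.

Let $P\ne 0$ be homogeneous, of degree at most $k$ along $Y_A$. For real $\tau>0$ let $T_\tau$ be the diagonal matrix with entries $\tau^{-\psi(a)}$. For a suitable real $c$ the polynomials $P_\tau=\tau^cP\circ T_\tau$ have a nonzero limit $P_0$ as $\tau\to 0$, and $\deg P_0=\deg P$. The vector $(\lambda t^a\tau^{-h_B(a)})_{a\in A}$ belongs to $Y_A$. Hence $P_\tau$ has degree at most $k$ in the direction
$$\left(\lambda t^a\tau^{\psi(a)-h_B(a)}\right)_{a\in A}.$$
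In the limit, $P_0$ has degree at most $k$ along $Y_{B\cap A}\subseteq\C^{B\cap A}\subseteq\C^A$, for every $B$.

Fix general values for the coordinates outside $B\cap A$, and take the homogeneous part of top degree of the resulting polynomial on $\C^{B\cap A}$. It still has degree at most $k$ along $Y_{B\cap A}$. So the degree of $P_0$ in the coordinates indexed by $B\cap A$ is at most $k\mu(B\cap A)$. Summing over the cells we get $\deg P\le k\sum_B\mu(B\cap A)$.
\end{proof}

A set without short relations is essentially a solution of the coin weighing problem, and a random set of $cn\ln n$ points of $\{0,1\}^n$ is the model \cite{ER}. Here the sets have to be the cells of a subdivision, so that their points cannot be chosen independently. The following estimate replaces independence. We write $\{x\}$ for the fractional part of $x$.

\begin{lemma0}\label{anti}
Let $u_0,\ldots,u_{p-1},v_0,\ldots,v_{p-1}$ be independent and uniform in $\R/\Z$. Let $(c_{st})$ be a real $p\times p$ matrix with $\omega\ge 1$ nonzero entries. Then, for an absolute constant $K$,
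$$\Pr\Big[\sum_{s,t}c_{st}\{u_s+v_t\}=0\Big]\le\min\left(\tfrac56,\ K\omega^{-1/4}\right).$$
\end{lemma0}

\begin{proof}
By symmetry we may assume that the number $R$ of nonzero rows is at least $\sqrt\omega$. Fix the $v_t$, which are almost surely distinct. The variables $\xi_s=\sum_tc_{st}\{u_s+v_t\}$, one for each nonzero row, are then independent. Put $\kappa_s=1-\max_y\Pr[\xi_s=y\mid v]$. The conditional probability of $\sum\xi_s=0$ is at most $1-\kappa_s$ for each $s$. By the Kolmogorov--Rogozin inequality \cite{Ro}, applied to intervals of length tending to zero, it is also at most
$$K_0\Big(\sum_s\kappa_s\Big)^{-1/2}\le K_0R^{-1/2}\cdot\frac1R\sum_s\kappa_s^{-1/2},$$
where $K_0$ is an absolute constant. So it is enough to prove that $\E\kappa_s\ge 1/6$ and $\E\kappa_s^{-1/2}\le 4$, where the averages are over $v$.

Suppose that the row $s$ has $j$ nonzero entries. The corresponding points $-v_t$ divide the circle into $j$ arcs. As a function of $u_s$, the variable $\xi_s$ has derivative $\sum_tc_{st}$ on each arc, and a nonzero jump at each of the $j$ points. If $\sum_tc_{st}\neq 0$, then $\kappa_s=1$. Otherwise $j\ge 2$, and $\xi_s$ is constant on each arc, with different values on consecutive arcs. If $L_1,\ldots,L_j$ are the lengths of the arcs in cyclic order, starting from the point with the smallest index $t$, we get
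$$\kappa_s\ge\sum_{i\le j/2}\min(L_{2i-1},L_{2i})=:\beta/2.$$

The vector $(L_i)$ is distributed as $(E_i/(E_1+\ldots+E_j))$, where the $E_i$ are independent standard exponential variables. The variables $2\min(E_1,E_2)$ and $|E_1-E_2|$ are again independent standard exponentials, with sum $E_1+E_2$. Hence $\beta$ has the Beta distribution with parameters $a=\lfloor j/2\rfloor$ and $b=\lceil j/2\rceil$. We get $\E\beta=a/j\ge 1/3$. For $j=2$ and $j=3$ the average of $\beta^{-1/2}$ is $2$ and $8/3$. For $j\ge 4$ we have $\E\beta^{-1}=(j-1)/(a-1)\le 4$, so $\E\beta^{-1/2}\le 2$. Both the required inequalities follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
The lower bound was proved in section 3. Let $n$ be large, and put
$$p=\left\lfloor\tfrac1{10}\sqrt{n\ln n}\right\rfloor,\qquad q=p^2,\qquad m=n-2p.$$
Then $n\ln n/120\le q\le n\ln n/100$ and $m\ge n/2$. Call the $n$ coordinates
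$$x,\quad y_1,\ldots,y_{p-1},\quad z_0,\ldots,z_{p-1},\quad w_1,\ldots,w_m.$$
We use the cells of the following $n$ affine functions:
$$\frac xq,\qquad\frac{x+ip}{q}-y_i\quad(1\le i<p),\qquad\frac{x+i}{p}-z_i\quad(0\le i<p),$$
$$f_j=\gamma_j+\sum_{i=1}^{p-1}\alpha_{ji}y_i+\sum_{i=1}^{p-1}\beta_{ji}(z_i-z_0)-w_j\quad(1\le j\le m).$$
The coefficients $\alpha_{ji},\beta_{ji},\gamma_j$ are independent and uniform in $[0,1)$.

In a cell the coordinate $x$ takes $q$ consecutive values, and it determines all the other coordinates. So every cell has exactly $q$ points. We label them by the pairs $(s,t)$, $0\le s,t<p$, such that $x\equiv ps+t\pmod q$. Up to additive constants depending on the cell we have
\begin{equation}\label{cell}
y_i=\mathbf{1}_{s\ge p-i},\qquad z_0=s,\qquad z_i-z_0=\mathbf{1}_{t\ge p-i}.
\end{equation}
It follows that $w_j$ varies by at most $2p$ in a cell, and so every coordinate varies by at most $q$.

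Call a cell \emph{good} if it has no relation of length at most $4q$. We claim that the cell $B$ containing a given point of $\Z^n$ is good with probability at least $1-1/q$.

The constants omitted in (\ref{cell}) are determined by the given point, and they do not depend on the random coefficients. Hence on $B$ we have
$$f_j\equiv\gamma_j'+\sum_{i\ge p-s}\alpha_{ji}+\sum_{i\ge p-t}\beta_{ji}\pmod 1,$$
where $\gamma'_j$ is uniform in $\R/\Z$ and independent of the $\alpha_{ji}$ and $\beta_{ji}$. Thus the array of the values of $f_j$ modulo $1$ has the distribution of the array $(u_s+v_t)$ of Lemma \ref{anti}, and these $m$ arrays are independent. A relation $(c_{st})$ on $B$ annihilates every affine function. Since $\lfloor f_j\rfloor$ is constant on $B$, it annihilates $\{f_j\}$ too. By Lemma \ref{anti}, a given integer matrix with $\omega\ge 1$ nonzero entries is a relation on $B$ with probability at most $\min(5/6,K\omega^{-1/4})^m$.

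There are at most $2^q\binom{5q}{q}\le 2^{6q}$ integer matrices of length at most $4q$, and at most $(9q^2)^{\sqrt n}$ of them have $\omega\le\sqrt n$. For the others $K\omega^{-1/4}\le n^{-1/10}$. The probability that $B$ is not good is therefore at most
$$(9q^2)^{\sqrt n}\,(5/6)^{n/2}+2^{6q}\,n^{-n/20}.$$
Since $6q\ln 2<0.042\,n\ln n$, this is smaller than $1/q$ for large $n$. The claim is proved.

We can now fix the coefficients in such a way that at most $N/q$ points of $A$ lie in cells which are not good. These cells contribute at most $N/q$ to the sum in Lemma \ref{degeneration}. Every good cell contributes at most $2$, by Lemma \ref{norelation}.

It remains to count the cells which meet $A$. They are contained in the simplex $a_i\ge -q$, $\sum a_i\le d+nq$. For $d\ge n^4$ the number of lattice points of this simplex is
$$\binom{n+d+2nq}{n}\le N\left(1+\frac{2nq}{d}\right)^n\le 2N.$$
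So there are at most $2N/q$ such cells, and we conclude that
$$\mu(n,d)\le 2\cdot\frac{2N}{q}+\frac Nq=\frac{5N}{q}\le\frac{600\,N}{n\ln n}.\qedhere$$
\end{proof}

\end{document}
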